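# The scaling hypothesis for sum kernels, and convergence to equilibrium without detailed balance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical scaling hypothesis for Smoluchowski's coagulation equation with kernel $x^\lambda+y^\lambda$, for every $\lambda\in(0,1)$. The self-similar profile of unit mass is unique, and it attracts every solution of finite mass. The fat-tailed profiles are also unique, and we characterize the domains of attraction. With fragmentation, we prove that Laurençot's stationary solutions are unique for a large range of exponents and, for sum kernels in this range, globally attracting. The results are non-perturbative and hold for any mass.

## 1. Introduction

We study the coagulation–fragmentation equation for positive measures $f_t$ on $(0,\infty)$:

$$
\frac{d}{dt}\int\phi\,df_t=\frac12\iint K(x,y)\,[\phi(x+y)-\phi(x)-\phi(y)]\,df_t\,df_t+\int a(x)\Big[\int_0^1\phi(zx)B(z)\,dz-\phi(x)\Big]df_t. \tag{1}
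$$

Here $B\ge0$ and $\int_0^1zB\,dz=1$. Write $M_p(f)=\int x^p\,df$, so that $M_1$ is the mass. Laurençot [L19] considered

$$
K=x^\alpha y^\beta+x^\beta y^\alpha,\quad 0\le\alpha\le\beta,\quad \alpha+\beta<1,\qquad a=x^\gamma,\ \gamma>0,\qquad B\in L^{p_0}(0,1),\ p_0>1. \tag{2}
$$

For every mass he constructed a stationary solution with finite moments of all orders greater than $\alpha+\beta$. The same fixed-point method gives self-similar solutions when $a=0$. As he notes, it says nothing about uniqueness or stability. We address these two questions in both settings.

### Previous results

For $a=0$, the *scaling hypothesis* asserts that finite-mass solutions approach a universal self-similar form; see [vDE].

- Menon and Pego [MP] proved it, and found the domains of attraction, for the solvable kernels $2$, $x+y$ and $xy$.
- Cañizo and Throm [CT] proved it for small bounded perturbations of the constant kernel. For the diagonal kernel, solutions can oscillate instead [LNV].
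- Self-similar profiles exist for large classes of kernels [FL05, EMR, NV]. Uniqueness is known near the constant kernel [NTV, T] and for $2(xy)^{-\alpha}$ [L18].
- For $x^\lambda+y^\lambda$, Cañizo and Mischler [CM] proved that two profiles of equal mass coincide *if* their moments $M_\lambda$ coincide.

To my knowledge, neither uniqueness nor convergence was known for this kernel for any $\lambda\in(0,1)$.

With fragmentation, the classical convergence results require detailed balance [AB, LM]. Without it, there are results for special coefficients [DS, DLP], for small mass in the discrete model [FM], and for small perturbations of constant kernels [BT].

### Pure coagulation

Let $e_s(x)=1-e^{-sx}$, and let $U[f](s)=\int e_s\,df$ be the Bernstein transform. Let $D_Lf$ denote the image of $f$ under $x\mapsto x/L$.

Take $K=x^\lambda+y^\lambda$ and $a=0$. A *solution* is a measurable family $(f_t)_{t>0}$ of nonzero measures such that $M_\lambda(f_t)$ is locally bounded on $(0,\infty)$ and (1) holds, integrated in time, for all $\phi=e_s$. Its *trace* is the monotone limit $U_0=\lim_{t\downarrow0}U[f_t]$. It has *initial datum* $f_0$ if $U_0=U[f_0]<\infty$. By [FL06], every nonzero measure with $M_\lambda(f_0)<\infty$ is the initial datum of a solution. This setting includes the discrete equation.

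**Theorem 1.** *Let $0<\lambda<\rho\le1$ and $\nu=\rho-\lambda$.*

*(i) There is exactly one solution with trace $s^\rho$. It is self-similar: $f_t=t^{-\rho/\nu}D_{t^{-1/\nu}}G_\rho$. The measure $G_\rho$ is the only profile for this scaling with $U[G_\rho](s)\sim s^\rho$ as $s\to0$. In particular, $G_1$ is the only self-similar profile of mass one.*

*(ii) If a solution has an initial datum of finite mass $m$, then for all bounded continuous $\psi$,*
$$
\lim_{T\to\infty}\frac1m\int\psi\Big(\frac{x}{(mT)^{1/(1-\lambda)}}\Big)\,x\,df_T=\int\psi(x)\,x\,dG_1 .
$$

*(iii) More generally, suppose that $\int_0^xy\,df_0(y)$ is regularly varying at infinity with index $1-\rho$. Choose $L=L(T)\to\infty$ with $TL^\lambda U_0(1/L)\to1$. Then*
$$
TL^\lambda D_Lf_T\longrightarrow G_\rho \tag{3}
$$
*when tested against any continuous $\phi$ with $|\phi(x)|\le C\min(1,x)$.*

*(iv) Conversely, if a solution with initial datum $f_0$ satisfies (3) for some continuous $L(T)\to\infty$, then $\int_0^xy\,df_0(y)$ is regularly varying with index $1-\rho$.*

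### Coagulation with fragmentation

**Theorem 2.** *Assume (2), and put $\lambda=\beta-\alpha$ and $\theta=\gamma-\alpha$. Suppose that $0\le\theta\le1$. If $\theta>0$, suppose that $z^{1-\theta}B(z)$ is nondecreasing. Assume one of the following:*

- *(a) $\lambda\le\cos(\pi\lambda/2)$, that is, $\lambda\le0.594\ldots$;*
- *(b) $\lambda+\theta>1$.*

*Then for each $m>0$ there is exactly one stationary solution $\varphi$ of mass $m$ with finite moments of all orders greater than $\alpha+\beta$.*

*Suppose also that $\alpha=0$. Let $(f_t)_{t\ge0}$ satisfy (1) for all $\phi=e_s$, with $M_1(f_t)=m$ and $M_0(f_t)+M_2(f_t)$ locally bounded on $[0,\infty)$. Then $xf_t\to x\varphi$ weakly. Put $U=U[f_t]$ and $V=U[\varphi]$. In case (a), the functional*
$$
\mathcal E=\int_0^\infty\Big(U-V-V\log\frac UV\Big)\frac{ds}{s^2}
$$
*is nonincreasing in time. In case (b), $\sup_{s>0}|\log(U/V)|$ decays exponentially.*

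For example, take uniform binary breakage, $B=2$, and $0.61\le\gamma\le1$. Then uniqueness holds for **every** kernel in (2). Indeed, $\alpha<(1-\lambda)/2$, so if (a) fails then $\lambda+\theta>\gamma+(3\lambda-1)/2>1$.

We do not prove convergence for $\alpha\ne0$, a rate in Theorem 1, or uniqueness for the remaining coefficients in (2).

### Method

For sum kernels, the Bernstein transform solves a closed equation containing a one-sided fractional derivative. We find a scale-invariant quantity $\Sigma$ that is constant on self-similar profiles and obeys a maximum principle (Proposition 5). Together with a sliding argument, this forces every solution with trace $s^\rho$ to be self-similar. Convergence then follows by compactness.

The use of the Bernstein transform follows [MP, DLP, TV]. The strategy is inspired by Aronson–Bénilan estimates, by Hamilton's treatment of eternal solutions of geometric flows, and by the sliding method of Berestycki and Nirenberg. The convexity argument in Section 6.2 is a form of the general relative entropy principle [MMP].

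## 2. The transformed equation

In Sections 2–5, $K=x^\lambda+y^\lambda$ with $0<\lambda<1$, and $a=0$. Primes denote derivatives in $s$. For a nonzero measure $f$ with $M=M_\lambda(f)<\infty$, put

$$
U=\int e_s\,df,\qquad N=\int x^\lambda e_s\,df,\qquad P=M-N=\int x^\lambda e^{-sx}df,
$$
$$
H=\frac{sU'}U,\qquad Q=-\frac P{P'}>0,\qquad \Sigma=H+QH'.
$$

These functions are real-analytic on $(0,\infty)$. Elementary bounds on $e_s$ give

$$
s^k|U^{(k)}|\le k!\,U,\qquad s^k|N^{(k)}|\le k!\,N,\qquad U\le s^pM_p\quad(0\le p\le1). \tag{4}
$$

Hence $0<H\le1$, $|sH'|\le3$ and $|\Sigma|\le1+3Q/s$.

For $0<p<1$ we have $x^p=c_p\int_0^\infty e_r(x)r^{-1-p}dr$, where $c_p=p/\Gamma(1-p)$. Let $\omega(dr)=c_\lambda r^{-1-\lambda}dr$ on $(0,\infty)$, and define

$$
\mathcal Au(s)=\int[u(s+r)-u(s)]\,\omega(dr)=\frac{c_\lambda}\lambda\int_0^\infty u'(s+r)\,r^{-\lambda}dr. \tag{5}
$$

Integration by parts gives

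$$
(\mathcal Au)'(s)=\mathcal Au'(s)=(1+\lambda)\int\frac{u(s+r)-u(s)-ru'(s)}r\,\omega(dr). \tag{6}
$$

These formulas are valid for smooth $u$ such that $|u|+s|u'|+s^2|u''|$ has a nondecreasing majorant that is $\omega$-integrable at infinity. This will hold wherever we use them. By Tonelli's theorem,

$$
P=\mathcal AU,\qquad N(s)=\int[U(r)+U(s)-U(s+r)]\,\omega(dr). \tag{7}
$$

The last integrand lies between $0$ and $U(\min(r,s))$.

Since $e_s(x)+e_s(y)-e_s(x+y)=e_s(x)e_s(y)$, equation (1) becomes

$$
\partial_tU=-UN. \tag{8}
$$

**Lemma 3.** *For any solution, $U$, $P$, $M$ and their $s$-derivatives are $C^1$ for $t,s>0$, and*
$$
\partial_tP=\mathcal A(UP)-MP. \tag{9}
$$
*There are $C$ and $\delta\in(0,\lambda)$, depending only on $\lambda$, such that every solution with finite trace satisfies*
$$
M(t)\le C/t,\qquad ts^{-\lambda}U(t,s)\le C\zeta^{-\delta},\quad\text{where }\zeta=ts^{-\lambda}U_0(s). \tag{10}
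$$

*Proof.* The function $UN$ increases in $s$. By Tonelli's theorem we may apply $\mathcal A$ to the integrated form of (8) at any $s\ge0$. This gives $\partial_tP=-\mathcal A(UN)$, which is (9).

Since $(UN)'\le2MU/s$ and $U/s$ decreases, (5) gives $0\le\mathcal A(UN)\le2M^2/\lambda$. So $U$, $P$ and $M=P(\cdot,0)$ are locally Lipschitz in $t$. The functions $U,P$ are locally bounded and holomorphic in $\operatorname{Re}s>0$, so all their $s$-derivatives are jointly continuous. By (4) and dominated convergence, the same holds for $\mathcal A(UN)$. The stated regularity follows.

There are constants $0<k_0\le k_1<1$ such that

$$
2k_0(xy)^\lambda\le K(x,y)\,[x^\lambda+y^\lambda-(x+y)^\lambda]\le2k_1(xy)^\lambda. \tag{11}
$$

Indeed, take $0<x\le y=1$. The middle expression divided by $x^\lambda$ is continuous, lies in $(0,2)$, and tends to $1$ as $x\to0$.

Written out, $\partial_tP=-\mathcal A(UN)$ is (1) with $\phi=x^\lambda e^{-sx}$. Taking $s=0$ gives $\dot M\le-k_0M^2$, so $M\le1/(k_0t)$. Subtracting gives (1) for $\phi=x^\lambda e_s$. With $A=e_s(x)$ and $A'=e_s(y)$,

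$$
x^\lambda A+y^\lambda A'-(x+y)^\lambda(A+A'-AA')\le AA'\,[x^\lambda+y^\lambda-(x+y)^\lambda],
$$

because the right side minus the left side is
$$
A(1-A')[(x+y)^\lambda-x^\lambda]+A'(1-A)[(x+y)^\lambda-y^\lambda].
$$
By (11), therefore, $\partial_tN\ge-k_1N^2$.

Fix $s$. Since $U\le s^\lambda/(k_0t)$, we have $\int_0^tN=\log(U_0/U)\ge\log(k_0\zeta)$. Let $t_1$ be the time at which $k_0\zeta=e$. Then $N\ge1/t_1$ at some time in $(0,t_1]$. Hence $N(t,s)\ge1/(t_1+k_1t)$ for $t\ge t_1$.

Integrating (8) gives $U\le CU_0\min(1,\zeta^{-1/k_1})$. So (10) holds for any $0<\delta<\min(\lambda,1/k_1-1)$. ∎

## 3. Solutions with trace $s^\rho$

Fix $\rho\in(\lambda,1]$, and let $\mathcal S$ be the set of solutions with trace $s^\rho$. For these solutions $\zeta=ts^\nu$. Put

$$
\varepsilon=\nu\delta/2,\qquad d=\nu\ \text{ if }\rho<1,\qquad d=1\ \text{ if }\rho=1.
$$

Then $2\varepsilon<\lambda$ and $\varepsilon<\nu\le1-\lambda$. The set $\mathcal S$ is invariant under the rescalings

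$$
U^\tau(t,s)=\tau^{\rho/\nu}U(\tau t,\tau^{-1/\nu}s),\qquad\tau>0. \tag{12}
$$

The quantities $\zeta$, $H$, $Q/s$ and $\Sigma$ take the same values at corresponding points. It therefore suffices to prove estimates at $t=1$, with constants uniform over $\mathcal S$.

**Lemma 4.** *Uniformly over $\mathcal S$,*
$$
s^\rho e^{-Cs^\nu}\le U(1,s)\le\min(s^\rho,Cs^\lambda,Cs^{\lambda-2\varepsilon}),\qquad N(t,s)\le C\min(s^\nu,s^d)\quad(t\le1). \tag{13}
$$
*The measures $x^\lambda f_1$ are tight on $(0,\infty)$, with masses bounded above and away from zero. For each $R$ there is $C_R$ such that, at $t=1$ and for $s\le R$,*
$$
P\ge\frac1{C_R},\qquad N'\ge\frac{s^{d-1}}{C_R},\qquad \frac Qs\ge\frac{s^{-\nu}}{C_R},\qquad|\Sigma|\le C_R. \tag{14}
$$

*Proof.* From $U\le s^\rho$ and (7) we get $N\le Cs^\nu$. Then (8) gives $U\ge s^\rho e^{-Cts^\nu}$. The other bounds on $U$ follow from (10).

If $\rho=1$, these bounds show that $xf_t$ is a probability measure. Put $w=(s-U)/s^2$. We use $e_s(x)\le sx$, Jensen's inequality, and $u(1-e^{-u})\le2(u-1+e^{-u})$:

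$$
\partial_tw\le\frac Ns\le\int\Big(\frac{e_s(x)}s\Big)^\lambda x\,df_t\le\Big(\int\frac{e_s(x)}s\,x\,df_t\Big)^\lambda\le(2w)^\lambda .
$$

Since $w(0+,s)=0$, we get $w\le C$ and $N\le Cs$ for $t\le1$. This proves (13).

By (13), $M_p(f_1)=c_p\int U(1,r)r^{-1-p}dr$ is bounded for each $p\in(\lambda-2\varepsilon,\rho)$. Also $M\ge U(1,1)\ge1/C$. This gives tightness, and hence positive lower bounds for $P$ and $N'$ on $(0,R]$.

If $\rho<1$, then (7), (13) and dominated convergence give, uniformly over $\mathcal S$,

$$
\lim_{s\to0}s^{-\nu}N(1,s)=n_\rho:=\int[r^\rho+1-(1+r)^\rho]\,\omega(dr)>0. \tag{15}
$$

By concavity, $sN'(s)\ge N(2s)-N(s)\ge s^\nu/C$ for small $s$. This proves the bound on $N'$. The bound on $Q/s$ follows from $Q/s\ge P/N$.

Finally, $H(1,s)=\rho-\int_0^1sN'\,dt$, so $|H'|\le Cs^{d-1}$ by (4) and (13). Thus $|\Sigma|\le1+M|H'|/N'\le C_R$. ∎

For a solution in $\mathcal S$, define the linear operators

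$$
\mathcal Tv=v+Qv',\qquad \mathcal Lv=\partial_tv-\mathcal A(Uv),
$$
$$
\mathcal JW(s)=\int_s^\infty J(s,r)\int_s^r[W(\xi)-W(s)]\,\Big(\frac1P\Big)'(\xi)\,d\xi\,dr,
$$
where
$$
J(s,r)=c_\lambda U(r)P(r)\big[(r-s)^{-1-\lambda}+(1+\lambda)Q(s)(r-s)^{-2-\lambda}\big].
$$

Both $J$ and $(1/P)'$ are positive. Thus $\mathcal JW\le0$ at a global maximum of $W$. The operators $\mathcal T$, $t\mathcal L$ and $t\mathcal J$ are invariant under (12). We also have

$$
\mathcal T1=1,\qquad\mathcal TP=0,\qquad\mathcal TH=\Sigma,\qquad(v/P)'=(1/P)'\,\mathcal Tv. \tag{16}
$$

The next identity is the main point of the paper.

**Proposition 5.** *Let $v$ be smooth in $s$, with $v$ and $v'$ of class $C^1$ in $(t,s)$, and suppose that $Uv$ satisfies the growth condition stated after (6). Then*
$$
(\partial_t-\mathcal J)\,\mathcal Tv=\mathcal T\mathcal Lv. \tag{17}
$$
*In particular, $\partial_t\Sigma=\mathcal J\Sigma$.*

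*Proof.* We have $\mathcal L1=-P$, and $\mathcal LP=-MP$ by (9). Equation (8) gives $\partial_tH=sP'$. Formula (5) gives $\mathcal A(UH)=\mathcal A(sU')=sP'+\lambda P$. Hence $\mathcal LH=-\lambda P$. So $\mathcal T\mathcal L$ annihilates $1$, $P$ and $H$, and the last assertion follows from (17).

To prove (17), fix a point $(t,s)$ and put $W=\mathcal Tv$. Define the constants $z=(v'/P')(t,s)$ and $W_0=W(t,s)$, and the function
$$
Z=v-zP-W_0 .
$$
Then $Z=Z'=0$ at $(t,s)$, while $\mathcal TZ=W-W_0$ and $\mathcal T\mathcal LZ=\mathcal T\mathcal Lv$ everywhere. Hence, at $(t,s)$,

$$
\partial_tW=\mathcal T\partial_tZ+(\partial_tQ)Z'=\mathcal T\mathcal Lv+\mathcal T\mathcal A(UZ).
$$

Since $UZ$ and its derivative vanish at $s$, formulas (5) and (6) give

$$
\mathcal T\mathcal A(UZ)(s)=\int_s^\infty J(s,r)\frac{Z(r)}{P(r)}\,dr .
$$

By (16), $Z(r)/P(r)=\int_s^r(W-W_0)(1/P)'\,d\xi$. So the last integral is $\mathcal JW(s)$. ∎

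## 4. Rigidity

Call a measure $g$ a *shape with exponent $\sigma$* if:

- $U\sim s^\rho$ as $s\to0$, and $U=O(s^{\lambda-2\varepsilon})$ as $s\to\infty$;
- $M_{1+\lambda}(g)<\infty$ in the case $\rho=1$;
- $\Sigma\equiv\sigma$.

The first condition implies $M_\lambda(g)<\infty$. The *dilations* $U\mapsto L^{-\rho}U(L\,\cdot)$ preserve shapes and their exponents.

**Lemma 6.** *Any two shapes are dilations of each other. In particular, they have the same exponent.*

*Proof.* **Step 1: asymptotics.** By (16), $(H-\sigma)/P$ is a constant $q$. The limits of $H$ at $0$ and $\infty$ therefore exist. The behaviour of $U$ forces $H(0+)=\rho$ and $0\le H(\infty)=\sigma<\lambda$. Hence $q>0$, and

$$
H=\sigma+qP=\rho-qN \tag{18}
$$

decreases strictly from $\rho$ to $\sigma$. By (5), $P=O(s^{-2\varepsilon})$ at infinity. So $s^{-\sigma}U$ has a positive finite limit there.

We claim that $\sigma>0$. Otherwise $g$ is a finite measure. Let $\hat g(s)=\int e^{-sx}dg$. Then (18) and Hölder's inequality give
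$$
s|\hat g'|=qUP\le C|\hat g'|^\lambda\hat g^{1-\lambda}.
$$
Thus $|(\log\hat g)'|\le Cs^{-1/(1-\lambda)}$ is integrable at infinity. This contradicts $\hat g(\infty)=0$.

Now $U'=HU/s$ is asymptotic to a positive multiple of $s^{\sigma-1}$ at infinity. Near zero, $N\sim n_\rho s^\nu$ if $\rho<1$, as in (15), and $N\sim M_{1+\lambda}s$ if $\rho=1$. By (5) and (18), there are positive constants $A_0,A_\infty$ with

$$
\rho-H\sim A_0s^d\quad(s\to0),\qquad H-\sigma\sim A_\infty s^{\sigma-\lambda}\quad(s\to\infty). \tag{19}
$$

**Step 2: sliding.** Take two shapes with $\sigma_1\ge\sigma_2$. Define $\ell(s)$ by $H_2(\ell(s)s)=H_1(s)$. By (19), $\ell$ extends to a finite continuous function on $[0,\infty]$ with $\ell(0)>0$.

If $\sigma_1>\sigma_2$, then $\ell(\infty)=0$, so $\ell$ attains its maximum at some $s_0\in[0,\infty)$.

If $\sigma_1=\sigma_2$, then $\ell(\infty)>0$, and either the maximum or the minimum is attained in $[0,\infty)$. Exchanging the shapes replaces $\ell$ by a reparametrization of $1/\ell$. So we may again assume that the maximum is attained at some $s_0\in[0,\infty)$.

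Dilate the second shape so that this maximum is $1$. Then $H_1\ge H_2$, so $U_1/U_2$ is nondecreasing. Let $A=(U_1/U_2)(s_0)$, with $A=1$ if $s_0=0$. The function $u=U_1-AU_2$ vanishes at $s_0$ and is nonnegative on $[s_0,\infty)$.

**Step 3: the contact point.** We show that $q_2\le Aq_1$.

- If $s_0>0$, then $H_1=H_2$ and $H_1'=H_2'$ at $s_0$. Thus $u'(s_0)=0$ and $q_1N_1'(s_0)=q_2N_2'(s_0)$. By (6), $AN_2'(s_0)-N_1'(s_0)=(\mathcal Au)'(s_0)\ge0$. The inequality follows.
- If $s_0=0$ and $\rho=1$, the same argument applies. Indeed, $u'(0)=0$, the identity $\ell(0)=1$ gives $q_1N_1'(0)=q_2N_2'(0)$, and (6) holds for $U_i$ at $0$ by Tonelli's theorem.
- If $s_0=0$ and $\rho<1$, then $\ell(0)=1$ and $N_i\sim n_\rho s^\nu$ give $q_1=q_2$.

In every case $H_1(s_0)=H_2(s_0)$, so (18) yields

$$
0\ge\sigma_2-\sigma_1=q_1P_1(s_0)-q_2P_2(s_0)\ge q_1\,\mathcal Au(s_0)=q_1\int u(s_0+r)\,\omega(dr)\ge0 .
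$$

Hence $u=0$ on $[s_0,\infty)$, and everywhere by analyticity. The behaviour at zero gives $A=1$. ∎

**Proposition 7.** *The set $\mathcal S$ has at most one element.*

*Proof.* Take a solution in $\mathcal S$. Fix $T>0$ and let $\Omega=(0,T]\times(0,\infty)$. We show that the supremum and infimum of $\Sigma$ on $\Omega$ are both exponents of shapes.

**Step 1: a barrier.** Let

$$
v=t^{\delta/4}s^\varepsilon=t^{-\delta/4}\zeta^{\delta/2},\qquad Y=\mathcal Tv=v\,(1+\varepsilon Q/s).
$$

For $\zeta\ge1$ we use $|\Sigma|\le1+3Q/s$. For $\zeta\le1$, (14) gives $|\Sigma|\le C$ and $Q/s\ge1/(C\zeta)$. Therefore

$$
\frac{1+|\Sigma|}Y\le Ct^{\delta/4}\min(\zeta^{-\delta/2},\zeta^{1-\delta/2}). \tag{20}
$$

The right side tends to zero as $(t,s)$ leaves every compact subset of $\Omega$.

Next take $t=1$ and $u=Uv$. By (4) and (13), $s|u'|+s^2|u''|\le C\min(s^{\lambda+\varepsilon},s^{\lambda-\varepsilon})$. Since $\lambda+\varepsilon<1$, the last expression in (5), applied to $u$ and $u'$, gives

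$$
|\mathcal Au|\le C\min(1,s^{-\varepsilon}),\qquad s|\mathcal Au'|\le C\min(s^\varepsilon,s^{-\varepsilon}).
$$

Also $Y\ge1/C$ for $s\le1$, by (14) and $\varepsilon<\nu$. Hence $|\mathcal T\mathcal Au|\le C\min(1,s^{-2\varepsilon})Y$. By (17) and scaling,

$$
t(\partial_t-\mathcal J)Y\ge\big[\delta/4-C\min(1,\zeta^{-\delta})\big]Y. \tag{21}
$$

**Step 2: $\Sigma$ is bounded above.** Let $\eta>0$. By (20), $W_\eta=\Sigma-\eta Y$ attains its maximum $m_\eta$ over $\Omega$ at some point $(t_\eta,s_\eta)$. There $\partial_tW_\eta\ge0$. Proposition 5 and (21) give, at this point,

$$
0\le-t\mathcal JW_\eta\le\eta\big[C\min(1,\zeta^{-\delta})-\delta/4\big]Y. \tag{22}
$$

This forces $t_\eta^{1/\nu}s_\eta=\zeta^{1/\nu}\le R$, with $R$ independent of $\eta$. By (14), $m_\eta\le C_R$.

Letting $\eta\to0$ shows that $\sigma_+=\sup_\Omega\Sigma$ is finite and that $m_\eta\to\sigma_+$. Moreover,
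$$
\eta Y(t_\eta,s_\eta)\le\sigma_+-m_\eta\to0 .
$$

**Step 3: $\sigma_+$ is the exponent of a shape.** Rescale by (12) with $\tau=t_\eta$. Let $g_\eta$ be the rescaled solution at time $1$, and let $\widetilde W_\eta(\xi)=W_\eta(t_\eta,t_\eta^{-1/\nu}\xi)$. Then $\widetilde W_\eta\le\min(m_\eta,\Sigma[g_\eta])$, and $\widetilde W_\eta$ attains $m_\eta$ at a point of $(0,R]$.

In the integral defining $\mathcal J$, keep only $\xi\in[R,R+1]$ and $r\in[R+1,R+2]$. There $J$ and $(1/P)'$ have uniform positive lower bounds, by Lemma 4. So (22) gives

$$
\int_R^{R+1}\big(m_\eta-\Sigma[g_\eta]\big)\,d\xi\le\int_R^{R+1}\big(m_\eta-\widetilde W_\eta\big)\,d\xi\le C\eta Y(t_\eta,s_\eta)\to0 .
$$

Since $\Sigma[g_\eta]\le\sigma_+$, it follows that $\Sigma[g_\eta]\to\sigma_+$ in $L^1(R,R+1)$.

By Lemma 4, a subsequence of $x^\lambda g_\eta$ converges weakly on $(0,\infty)$ to a nonzero measure $x^\lambda g$. The functions $U,N,P$ and their derivatives converge pointwise. Thus $g$ satisfies the bounds (13), and $\Sigma[g]=\sigma_+$ on $[R,R+1]$. By analyticity, $g$ is a shape with exponent $\sigma_+$.

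**Step 4: conclusion.** The same argument applied to $-\Sigma$ shows that $\inf_\Omega\Sigma$ is the exponent of a shape. By Lemma 6, $\Sigma$ is constant on $\Omega$. As $T$ is arbitrary, every $f_t$ is a shape.

Fix a reference shape, with data $U_*,N_*,M_*,q_*$. By Lemma 6,
$$
U(t,s)=\ell(t)^{-\rho}U_*(\ell(t)s).
$$
The function $\ell$ is $C^1$ because $M=\ell^{-\nu}M_*$. By (18), equation (8) reads
$$
q_*\frac{\dot\ell}{\ell}N_*(\ell s)=\ell^{-\nu}N_*(\ell s).
$$
So $\ell^\nu$ has derivative $\nu/q_*$. Also $\ell(0+)=0$, since otherwise the trace would be $O(s^\lambda)$ at infinity. Thus $\ell^\nu=\nu t/q_*$, which determines the solution. ∎

## 5. Proof of Theorem 1

By Karamata's theorems and the monotone density theorem [BGT, Chapter 1], the following are equivalent:

- $\int_0^xy\,df_0$ is regularly varying at infinity with index $1-\rho$;
- $U_0$ is regularly varying at zero with index $\rho$;
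- $H_0=sU_0'/U_0\to\rho$ as $s\to0$.

**Proof of (iii).** The functions $U^T(t,s)=TL^\lambda U(Tt,s/L)$ are transforms of solutions. Their traces $U_0^T$ converge to $s^\rho$. Fix $\rho'\in(\lambda,\rho)$. Potter's bounds and concavity give $U_0^T(s)\le C\max(s^{\rho'},s)$ for large $T$.

By (7), $N^T(t,s)$ is bounded uniformly in $t$ and $T$, locally uniformly in $s$. So $U^T$ is locally equi-Lipschitz on $[0,\infty)\times(0,\infty)$. Every sequence $T\to\infty$ therefore has a subsequence along which $U^T$ converges locally uniformly to some $\bar U$, with $\bar U(0,s)=s^\rho$.

Pointwise limits of Bernstein functions are Bernstein functions [SSV, Chapter 3]. For $t>0$ we have $\bar U(t,s)\le Cs^\lambda/t$ by (10), so $\bar U(t,\cdot)$ has no constant or linear part. It is thus the transform of a measure $\bar f_t$. Fatou's lemma gives $M_\lambda(\bar f_t)=\int\bar U\,d\omega\le C/t$.

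Dominated convergence in (7) gives $N^T\to\bar N$. Hence $\bar U=s^\rho\exp(-\int_0^t\bar N)$, and $\bar f\in\mathcal S$. By Proposition 7 the limit does not depend on the subsequence. Put $G_\rho=\bar f_1$.

Let $f^T=TL^\lambda D_Lf_T$. The finite measures $e_1f^T$ have Laplace transforms $U^T(1,s+1)-U^T(1,s)$ for $s\ge0$. They therefore converge weakly to $e_1G_\rho$. As the limit does not charge $0$, this proves (3).

**Proof of (i).** Apply (iii) to the solution from [FL06] with datum $\delta_1$ if $\rho=1$, or $x^{-1-\rho}\mathbf 1_{x>1}dx$ if $\rho<1$. This shows that $\mathcal S$ is nonempty. Its unique element is fixed by (12), so it is self-similar. By (13), $U[G_\rho]\sim s^\rho$ at zero.

Conversely, suppose that $U[G]\sim s^\rho$ and that $t^{-\rho/\nu}D_{t^{-1/\nu}}G$ satisfies (8). Then $N[G]=(\rho-H[G])/\nu$ is bounded, so $M_\lambda(G)<\infty$ automatically. The family belongs to $\mathcal S$, and $G=G_\rho$.

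**Proof of (ii).** Here $U_0\sim ms$, so (iii) applies with $\rho=1$ and $L=(mT)^{1/(1-\lambda)}$. Since $N\le ms^{1-\lambda}$, equation (8) shows that mass is conserved. The measures $xf^T=m^{-1}D_L(xf_T)$ are therefore probability measures. They converge vaguely to the probability measure $xG_1$, hence weakly.

**Proof of (iv).** Write $H_\rho=H[G_\rho]$. Convergence of concave functions to a smooth limit implies convergence of derivatives. So (3) gives $H(T,\eta/L)\to H_\rho(\eta)$ for each $\eta\in(0,1)$. By (8) and (4),

$$
0\le H_0(s)-H(T,s)\le\int_0^TN(t,s)\,dt. \tag{23}
$$

Since $L$ is continuous, each small $s$ can be written as $\eta/L(T)$, with $T\to\infty$ as $s\to0$. Hence $\liminf_{s\to0}H_0\ge H_\rho(\eta)$. Letting $\eta\to0$ gives $\liminf H_0\ge\rho$.

Thus $s^{-\rho'}U_0(s)$ increases for small $s$, and (7) gives $N(t,s)\le Cs^{-\lambda}U_0(s)$ there. Moreover, $TL^\lambda U(T,1/L)$ has a positive limit, so (10) shows that $TL^\lambda U_0(1/L)$ is bounded. At $s=\eta/L$, the right side of (23) is therefore at most $C\eta^{\rho'-\lambda}$.

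We conclude that $\limsup H_0\le\rho+C\eta^{\rho'-\lambda}$ for every $\eta$. So $H_0\to\rho$. ∎

## 6. Proof of Theorem 2

### 6.1 Reduction and the fragmentation operator

For the kernel $x^\lambda+y^\lambda$, $0\le\lambda<1$, and the rate $x^\theta$, equation (1) gives

$$
\partial_tU=-UN+\mathcal FU,\qquad\mathcal FU(s)=\int x^\theta\Big[\int_0^1e_s(zx)B(z)\,dz-e_s(x)\Big]df. \tag{24}
$$

Let $b_n=\int_0^1z^nB\,dz$. Then $b_0>b_1=1>b_n$ for $n\ge2$, and $0\le\mathcal FU\le b_0\int x^\theta e_s\,df$.

If $\varphi$ is stationary for (2), then $g=x^\alpha\varphi$ is stationary for (24). Write $V=U[g]$ and $N_V=N[g]$. The measure $g$ has finite moments of all orders greater than $\beta$, and $\lambda\le\beta<(1+\lambda)/2$.

In case (a), fix $p\in(\beta,(1+\lambda)/2)$. In case (b), put $p=0$. In both cases $M_p(g)<\infty$. Indeed, in case (b) we have $\theta>0$, and Hölder's inequality gives $VN_V=\mathcal FV\le b_0V^{1-\theta}M_1(g)^\theta$. Since $N_V$ increases, $V$ is bounded.

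**Proposition 8.** *Let $(f_t)_{t\ge0}$ solve (24), with $M_1(f_t)=M_1(g)=:m$ and $M_p(f_t)+M_2(f_t)$ locally bounded. Then $U(t,s)\to V(s)$ for all $s$. In case (a), $\mathcal E$ is nonincreasing. In case (b), $\sup_s|\log(U/V)|$ decays exponentially.*

This implies Theorem 2, as follows. Existence is [L19, Theorem 1.1]. The map $g\mapsto L^{\theta-\lambda}D_{1/L}g$ preserves stationarity. It multiplies $M_1(g)$ by $L^{1+\theta-\lambda}$, and it multiplies $M_1(\varphi)=M_{1-\alpha}(g)$ by $L^{1+\gamma-\alpha-\beta}$. Both exponents are positive.

Given two stationary solutions, rescale one so that the values of $M_1(g)$ agree. By Proposition 8 they then coincide. If the original masses were equal, then $L=1$. This proves uniqueness.

For $\alpha=0$, the convergence $U\to V$ gives $U'\to V'$. These are the Laplace transforms of $xf_t$ and $x\varphi$, so weak convergence follows.

To prove Proposition 8 we need a positivity property of $\mathcal F$. We extend $\mathcal F$ linearly, setting it to zero on the function $s\mapsto s$.

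**Lemma 9.** *If $\theta<1$, there is a function $j$ with $\int_0^\infty(1+r)|j|\,dr<\infty$ such that*
$$
\mathcal FU(s)=s^{1-\theta}\int_0^\infty U'(rs)j(r)\,dr,\qquad\int j\,dr=0,\qquad\int r^\theta j\,dr\le0 .
$$
*It satisfies $\int w'j\,dr\ge0$ whenever $w\in C^1(0,\infty)$, $w\ge0$, $w(0+)=w(1)=0$ and $|w'(r)|\le C(1+r)$.*

*For all $\theta\in[0,1]$, the following holds. Let $u$ be a difference of transforms of finite-mass measures, plus a multiple of $s$. If $u\ge0$ and $u(s)=0$ at some $s>0$, then $\mathcal Fu(s)\ge0$.*

*Proof.* With the convention $r_+^{-\theta}=r^{-\theta}\mathbf 1_{r>0}$, define

$$
\Gamma(1-\theta)\,j(r)=(b_0-1)r^{-\theta}+(r-1)_+^{-\theta}-\int_0^1(r-z)_+^{-\theta}B(z)\,dz .
$$

Its Laplace transform is $x^{\theta-1}\big[b_0-1+e^{-x}-\int_0^1e^{-zx}B\,dz\big]$. This gives the formula for $\mathcal FU$.

For $r<1$, the integral in the definition of $j$ equals $\int_0^1r^{1-\theta}B(rz)(1-z)^{-\theta}dz$. This is nondecreasing in $r$ by hypothesis; for $\theta=0$ it is $\int_0^rB$. For $r>1$, the binomial series gives

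$$
\Gamma(1-\theta)\,j(r)=\sum_{n\ge2}\frac{\theta(\theta+1)\cdots(\theta+n-1)}{n!}\,(1-b_n)\,r^{-n-\theta}.
$$

So $j$ is nonincreasing on $(0,1)$ and on $(1,\infty)$, and it has the stated integrability. Integrating by parts on each interval gives $\int w'j\ge0$. The boundary terms vanish at $0$ and $1$ because $j$ is monotone and integrable there, and at infinity by the series.

The Laplace transform of $j$ is $O(x^{1+\theta})$ at zero. Thus $\int j=0$ and $\theta\int rj=0$. Taking $w=(1-\theta)r+\theta r^2-r^{1+\theta}\ge0$ gives $\int r^\theta j\le0$.

The last assertion follows by taking $w(r)=u(rs)$. If $\theta=1$, the hypothesis on $B$ also holds for all smaller exponents, and we let $\theta\uparrow1$ in the definition of $\mathcal F$. ∎

Mass conservation gives $U\le ms$, $N\le ms^{1-\lambda}$ and $\mathcal FU\le b_0ms^{1-\theta}$. So $U(\cdot,s)$ is Lipschitz on $[0,\infty)$. It follows that $xf_t$ is weakly continuous in $t$, and then that $U$ is $C^1$ in $t$.

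### 6.2 Case (a): an entropy

Let $E=U-V-V\log(U/V)$. As a function of $(U,V)$ it is convex and homogeneous of degree one. Its partial derivatives are $E_U=1-V/U$ and $E_V=\log(V/U)$. Using (24) for $U$ and for $V$, we find

$$
\partial_tE=-EN_V-(U-V)(N-N_V)+\big(E_U\mathcal FU+E_V\mathcal FV\big). \tag{25}
$$

Locally uniformly in time, the moment bounds give

$$
|U-V|\le Cs^2,\qquad C^{-1}\min(1,s)\le U\le C\min(s,s^p),\qquad N\le C\min(s,s^{p-\lambda}),\qquad\mathcal FU\le CU,
$$

and likewise for $V$. So every term in (25) is $O(s^2)$ at zero and $O(s^{2p-\lambda}\log s)$ at infinity. Since $2p-\lambda<1$, we may integrate against $s^{-2}ds$. Also $E'=E_UU'+E_VV'$ is $O(s)$ at zero and $O(s^{p-1}\log s)$ at infinity.

**The fragmentation term.** Let $\theta<1$ and fix $s$. By convexity and homogeneity,
$$
w(r)=E(rs)-E_U(s)U(rs)-E_V(s)V(rs)
$$
is nonnegative and vanishes at $0$ and $1$. Lemma 9 gives
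$$
E_U\mathcal FU+E_V\mathcal FV\le s^{1-\theta}\int E'(rs)j(r)\,dr .
$$
By Fubini's theorem and an integration by parts,

$$
\int_0^\infty\big(E_U\mathcal FU+E_V\mathcal FV\big)\frac{ds}{s^2}\le(1+\theta)\int r^\theta j\,dr\int_0^\infty E\,s^{-2-\theta}ds\le0 .
$$

This argument uses only the moment bounds on the two measures. The left side is therefore also nonpositive for $\theta=1$, by dominated convergence as $\theta\uparrow1$.

**The coagulation term.** Let $z=(1+\lambda)/2+i\xi$ and $\mu(z)=\int x^z\,d(f_t-g)$. Then

$$
\int_0^\infty(U-V)s^{-z}\frac{ds}s=-\Gamma(-z)\mu(z),\qquad\int_0^\infty(N-N_V)s^{\lambda-z}\frac{ds}s=-\Gamma(\lambda-z)\mu(z).
$$

Since $\overline{\lambda-z}=z-1$, Plancherel's theorem and the reflection formula give

$$
\int_0^\infty(U-V)(N-N_V)\frac{ds}{s^2}=\frac12\int_{\mathbb R}\operatorname{Re}\frac1{z(1-z)\sin\pi z}\;|\mu(z)|^2\,d\xi .
$$

The real part of $z(1-z)\sin\pi z$ is

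$$
\Big(\frac{1-\lambda^2}4+\xi^2\Big)\cos\frac{\pi\lambda}2\,\cosh\pi\xi-\lambda\xi\,\sin\frac{\pi\lambda}2\,\sinh\pi\xi .
$$

This is at least $|\xi|\cosh(\pi\xi)\big[\sqrt{1-\lambda^2}\cos\frac{\pi\lambda}2-\lambda\sin\frac{\pi\lambda}2\big]$, which is nonnegative by (a).

**Conclusion.** We have proved

$$
\frac{d\mathcal E}{dt}\le-\int_0^\infty EN_V\,\frac{ds}{s^2}.
$$

So $\int_0^\infty E(t,s)\,dt<\infty$ for almost every $s$. Since $E\ge(\sqrt U-\sqrt V)^2$ and $U(\cdot,s)$ is Lipschitz, $U(t,s)\to V(s)$ for these $s$. Monotonicity in $s$ extends this to all $s$. ∎

### 6.3 Case (b): shrinking barriers

Here $0<\lambda<1$. For Lipschitz $u$ with $u(0)=0$, put
$$
\mathcal Nu(s)=\int[u(r)+u(s)-u(s+r)]\,\omega(dr).
$$
Then $\mathcal NU=N$, and $\mathcal N$ annihilates multiples of $s$. Since the density of $\omega$ decreases,

$$
u(s)=0\ \text{ and }\ u\ge0\text{ on }[s,\infty)\quad\Longrightarrow\quad\mathcal Nu(s)\le\int_0^su\,d\omega. \tag{26}
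$$

Let $V_L(s)=V(Ls)/L$, which decreases in $L$. By scaling and stationarity,

$$
\mathcal NV_L(s)=L^{\lambda-1}N_V(Ls),\qquad\mathcal FV_L(s)=L^\theta V_L(s)N_V(Ls). \tag{27}
$$

For $h>0$ put $\Delta_h=\int(V(r)-hr)_+\,\omega(dr)$. Then

$$
\int(V_L(r)-hr)_+\,\omega(dr)=L^{\lambda-1}\Delta_h,\qquad\Delta_h\le N_V(s)\ \text{ if }h=V(s)/s. \tag{28}
$$

The inequality is (26) applied to $u(r)=hr-V(r)$.

Both $U(0,s)/s$ and $V(s)/s$ decrease strictly from $m$ to $0$. Each behaves like $m-M_2s/2$ at zero and like $M_0/s$ at infinity, with its own moments. So $V_{e^{\ell_0}}\le U(0,\cdot)\le V_{e^{-\ell_0}}$ for some $\ell_0>0$.

Let $H_V=sV'/V$. Since $1-H_V\le\min(1,Cs)$ and $N_V\ge\min(1,s)/C$, there is $k>0$ with $k(1-H_V)\le N_V$. Define $\ell(t)$ by

$$
\dot\ell=-k\big(e^{-(1-\lambda)\ell}-e^{-\theta\ell}\big),\qquad\ell(0)=\ell_0 .
$$

By (b), $\ell$ decreases to zero exponentially. In this subsection write $a=e^{-\ell}$ and $b=e^\ell$. We have $L\,\partial_LV_L=-(1-H_V(Ls))V_L$ and $b^\theta-a^{\lambda-1}\ge b^{\lambda-1}-a^\theta>0$. Hence

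$$
\partial_tV_a\ge-(b^{\lambda-1}-a^\theta)V_a\,N_V(as),\qquad\partial_tV_b\le(b^\theta-a^{\lambda-1})V_b\,N_V(bs). \tag{29}
$$

We claim that there is $\Lambda$ such that, for all $\eta_0>0$,

$$
V_b-\eta s<U<V_a+\eta s,\qquad\text{where }\eta=\eta_0e^{\Lambda t}. \tag{30}
$$

The functions $U/s$, $V_a/s$ and $V_b/s$ have the same limits at zero and at infinity, locally uniformly in time. So if (30) fails, there is a first contact at some $t>0$ and $s\in(0,\infty)$.

For an upper contact, put $L=a$ and $u(r)=V_a(r)+\eta r-U(r)$. For a lower contact, put $L=b$ and $u(r)=U(r)-V_b(r)+\eta r$. Then $u\ge0$ and $u(s)=0$, so $\mathcal Fu(s)\ge0$ by Lemma 9.

Let $h=V_L(s)/s$. In both cases,

$$
u(r)\le(V_a(r)-hr)_+-(V_b(r)-hr)_++2\eta r\qquad(0<r<s).
$$

For an upper contact this follows from $U\ge V_b-\eta r$ and from $U\ge hr$, which holds by concavity. For a lower contact it follows from $U\le V_a+\eta r$ and $V_a\ge V_b\ge hr$. By (26) and (28),

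$$
\mathcal Nu(s)\le(a^{\lambda-1}-b^{\lambda-1})N_V(Ls)+C\eta s^{1-\lambda}.
$$

Note also that $V_a,V_b\le Cs^\lambda$, uniformly in time.

At an upper contact, (27) now gives $N\ge b^{\lambda-1}N_V(as)-C\eta s^{1-\lambda}$. Using (29),
$$
\partial_tU\le-V_aN+\mathcal FV_a\le\partial_tV_a+C'\eta s .
$$
At a lower contact, $N\le a^{\lambda-1}N_V(bs)+C\eta s^{1-\lambda}$, and
$$
\partial_tU\ge-V_bN+\mathcal FV_b\ge\partial_tV_b-C'\eta s .
$$

The constant $C'$ is independent of $t$, $\eta_0$ and $\Lambda$. For $\Lambda>C'$, either inequality contradicts first contact. This proves (30).

Letting $\eta_0\to0$ gives $V/b\le V_b\le U\le V_a\le V/a$. Thus $|\log(U/V)|\le\ell(t)$. This completes the proofs of Proposition 8 and Theorem 2. ∎
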